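\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linktoc=all,linkcolor=blue,citecolor=red}

\newcommand{\ba}{\mathbb A}
\newcommand{\bd}{\mathbb D}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Aff}{\mathbf A}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\bfs}{\mathbf s}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fN}{\mathfrak N}
\newcommand{\oH}{\overline H}
\newcommand{\tG}{\widetilde G}
\newcommand{\Xcr}{X^{\mathrm{cr}}}
\newcommand{\la}{\langle}
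\newcommand{\ra}{\rangle}
\newcommand{\bs}{\backslash}
\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\title[A Ramanujan bound on covering groups]{A Ramanujan bound for Whittaker coefficients on Brylinski-Deligne covering groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the Whittaker coefficients of genuine cusp forms on Brylinski-Deligne covers of split reductive groups over global function fields. At minuscule indices, in particular at all squarefree indices on $\GL_r$, we obtain the Ramanujan bound up to an exponent that tends to zero as the constant field grows, uniformly in the degree of the cover.
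\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a cusp form on a linear reductive group, the size of the Whittaker coefficients is governed by local theory. Uniqueness of Whittaker models factors each coefficient into an Euler product, and the Casselman-Shalika formula \cite{CS80} writes each unramified factor as $\delta_B^{1/2}$ times a character value of the dual group. The Ramanujan conjecture then predicts that the coefficient is at most $\delta_B^{1/2}$ times a factor of divisor type. For $\GL_r$ over a function field this is a theorem of L.~Lafforgue \cite{LLaf02}.

On a covering group this argument breaks down at the first step. The local formulas of \cite{CO13,McN16} describe a whole space of unramified Whittaker functions. Closed formulas exist for theta representations and their relatives \cite{KP84,Suz98,Cai19}, and they determine the global coefficients when that space is a line. For a general cusp form the global Whittaker functional does not factor, and the Hecke eigenvalues do not control the coefficients at squarefree indices. Already on the double cover of $\GL_2$ the squares of these coefficients are central $L$-values \cite{Wal81}, and the expected bound amounts to the Lindel\"of hypothesis. On higher covers no interpretation by $L$-values is known in general. This leaves the following question:
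\begin{itemize}
\item Do the Whittaker coefficients of genuine cusp forms satisfy the Ramanujan bound, although no local formula accounts for them?
\end{itemize}

We answer it over function fields with a large constant field, in every degree and every rank.

Let $F$ be a global function field with constant field $\mathbb F_q$. Let $H$ be a split reductive group for which the characteristic is very good; for $\GL_r$ this means that it does not divide $r$. Let $\oH$ be a Brylinski-Deligne cover of $H$ of any degree $n$. An \emph{index} is a finitely supported family $\lam=(\lam_v)$ of dominant coweights. It determines an element $\bfs_\lam$ of the adelic torus, and we define $\|\lam\|$ by $\delta_B(\bfs_\lam)=q^{-\|\lam\|}$. Let $\lam_v^\circ$ be the smallest dominant coweight below $\lam_v$. We call $\lam$ \emph{minuscule} if $\lam=\lam^\circ$. The trivial bound for a Whittaker coefficient $W_\phi(\bfs_\lam)$ is $O(1)$.

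\begin{Thm}[Theorem \ref{thm:main}]\label{thm:intro}
There is a constant $C$, depending only on the root system of $H$, such that every genuine cusp form $\phi$ on $\oH(\ba)$ satisfies
\[
|W_\phi(\bfs_\lam)|\ll_\phi C^{\|\lam\|}\,q^{-(\|\lam\|+\|\lam^\circ\|)/4}
\]
for all indices $\lam$. In particular, if $\lam$ is minuscule, then
\[
|W_\phi(\bfs_\lam)|\ll_\phi C^{\|\lam\|}\,\delta_B^{1/2}(\bfs_\lam).
\]
\end{Thm}

For $\GL_r$, an index is minuscule exactly when the divisor $D=\sum_v(\lam_{v,1}-\lam_{v,r})\,v$ is squarefree. Put $|D|=q^{\deg D}$.

\begin{Cor}[Corollary \ref{cor:gl}]
For $r\ge 2$ and $\epsilon>0$ there is a number $q_0(r,\epsilon)$ with the following property. If $q\geq q_0$ is prime to $r$, then every genuine cusp form on every Brylinski-Deligne cover of $\GL_r$ over $F$ satisfies
\[
\delta_B^{-1/2}(\bfs_\lam)\,|W_\phi(\bfs_\lam)|\ll_\phi |D|^{\epsilon}\qquad\text{for squarefree }D.
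\]
\end{Cor}

The threshold $q_0$ does not depend on the curve, the cover, the level or the form. The result nevertheless falls short of the full conjecture. For a fixed $q$ we obtain the exponent $O_r(1/\log q)$ rather than every $\epsilon$, and for small $q$ we obtain nothing. The method does not apply to number fields.

The closest earlier result is due to Altu\u{g} and Tsimerman \cite{AT14}. They treat $n=r=2$ over $\mathbb F_q(t)$, under a restriction on ramification, and obtain every $\epsilon$ by combining a formula of Waldspurger type with the Riemann hypothesis over function fields. Over $\mathbb Q$, the Weil exponent $1/4$ for $n=r=2$ was first improved by Iwaniec \cite{Iwa87} and Duke \cite{Duk88}. For cubic cusp forms on $\GL_2$, Dunn \cite{Dun25} found cancellation on average over primes. For general cusp forms with $n\geq3$, we know of no published pointwise bound beyond the exponent $1/4$ on $\GL_2$, and of no bound close to the expected one in higher rank.

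The proof uses neither Hecke operators nor $L$-functions. We write a Whittaker coefficient as an exponential sum over an affine space of dimension about $\|\lam\|$, which carries a contracting action of $\Gm$. Hyperbolic localization concentrates the cohomology on a critical locus consisting of Higgs bundles. Its dimension is computed by the Gindikin-Karpelevich formula, and is bounded when $\lam$ is minuscule. The cover enters only through a rank one local system of order prime to $q$, and neither the critical locus nor our bound for the Betti numbers depends on it.

Several of these ideas have precedents. The geometry of Whittaker coefficients comes from \cite{FGV01}, and from \cite{Lys17} for covers. Nadler and Taylor \cite{NT} used the contracting action and hyperbolic localization to identify the Whittaker functional with a microstalk, for nilpotent sheaves over $\mathbb C$; see also \cite{FR}. Here we work in positive characteristic, with sheaves that need not be nilpotent, and with an index tending to infinity. Sawin \cite{Saw21} bounded automorphic forms over large constant fields by controlling cohomological degrees and Betti numbers. Our estimate for Betti numbers adapts the method of Katz \cite{Kat01}.

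The paper is organized as follows. Sect.~\ref{sec:prelim} collects the facts that we quote. In Sect.~\ref{sec:sums} we express Whittaker coefficients on a simply connected group as exponential sums. The critical locus is studied in Sect.~\ref{sec:critical}. We prove the vanishing theorem in Sect.~\ref{sec:vanishing} and bound the Betti numbers in Sect.~\ref{sec:betti}. Sect.~\ref{sec:main} contains the main result and its specialization to general linear groups.

\section{Preliminaries}\label{sec:prelim}

Let $k$ be a finite field with $q$ elements and characteristic $p$. Let $\Sigma$ be a smooth projective geometrically connected curve over $k$ of genus $g_\Sigma$, with canonical bundle $\Omega$, function field $F$ and adele ring $\ba$. Fix a uniformizer $\varpi_v$ of $\cO_v$ at each place $v$. For an adele $x$ and a rational differential $\omega$, let $\Res(x\omega)\in k$ be the sum of the traces of the local residues. Fix a nontrivial character $\psi$ of $k$. Affine space is denoted by $\Aff^m$.

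\subsection{Root data}

Let $H$ be a split connected reductive group over $k$, with split maximal torus $T_H$, cocharacter lattice $Y$ and connected center $Z_H$. Let $G$ be the simply connected cover of its derived group, and $T\subset G$ the corresponding torus. Let $\Delta$ be a set of simple roots, and $U$, $U^-$ the associated maximal unipotent subgroups. We fix root homomorphisms $e_\al$. The coroot and coweight lattices are $Y^{sc}\subset Y^{ad}$. Let $\rho$ be half the sum of the positive roots. Let $\varrho:\Gm\to T$ be the sum of the positive coroots, so that $\al(\varrho(s))=s^2$ for $\al\in\Delta$.

For a dominant coweight $\mu$, the dominant coweights in $\mu+Y^{sc}$ have a least element $\mu^\circ$. One has $\mu=\mu^\circ$ if and only if $\la\al,\mu\ra\le1$ for all roots $\al$. For an index $\lam$ we put
\[
\lam^\circ=(\lam_v^\circ),\qquad \|\lam\|=\sum_v\la2\rho,\lam_v\ra\deg v .
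\]
The numbers $\|\lam\|$ and $\|\lam^\circ\|$ depend only on the images of the $\lam_v$ in $Y^{ad}$.

We assume throughout that $p$ is very good for $G$. Then the Lie algebra $\fg$ has a nondegenerate invariant form $(\ ,\ )$, for which $\fu^\perp$ is the Borel subalgebra $\fb$. The ring $k[\fg]^G$ has homogeneous generators $I_j$ of degrees $d_j>0$. For $\al\in\Delta$, choose $\mathsf f_\al\in\fg_{-\al}$ with $(de_\al(1),\mathsf f_\al)=1$, and put $\mathsf f=\sum_{\al\in\Delta}\mathsf f_\al$. We need the following part of Kostant's theorem on the regular slice.

\begin{Lem}[{\cite[Sect.~3.2]{Ric17}}]\label{lem:kostant}
The map $u\mapsto\Ad(u)\mathsf f$ is an isomorphism from $U$ onto the subscheme of $\mathsf f+\fb$ where all the $I_j$ vanish.
\end{Lem}

Let $\mathcal P(\beta)$ be the number of ways to write $\beta\in Y^{sc}$ as a sum of positive coroots.

\begin{Lem}\label{lem:gk}
Let $L$ be a local field with ring of integers $\cO$, uniformizer $\varpi$ and residue field of size $Q$. For $\nu,\beta\in Y^{sc}$, the set
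\[
U(L)\varpi^{\nu}G(\cO)\ \cap\ U^-(L)\varpi^{\nu-\beta}G(\cO)
\]
consists of at most $\mathcal P(\beta)Q^{\la\rho,\beta\ra}$ cosets of $G(\cO)$.
\end{Lem}

\begin{proof}
Translating by $\varpi^{-\nu}$, we see that the number of cosets $n_\beta$ does not depend on $\nu$. The Gindikin-Karpelevich formula \cite{Lan71} reads
\[
\sum_\beta n_\beta Q^{-\la\rho,\beta\ra}e^\beta=\prod_{\al>0}\frac{1-Q^{-1}e^{\al^\vee}}{1-e^{\al^\vee}}=\prod_{\al>0}\Big(1+(1-Q^{-1})\sum_{j\ge1}e^{j\al^\vee}\Big).
\]
The coefficient of $e^\beta$ on the right is at most $\mathcal P(\beta)$.
\end{proof}

\subsection{Covering groups}\label{sec:covers}

Let $n$ divide $q-1$. An extension of $H_F$ by $\mathbb K_2$ gives a central extension $\oH(\ba)$ of $H(\ba)$ by $\mu_n$, which splits canonically over $H(F)$ and over $U(\ba)$ \cite{BD01}. The preimage of the group $Z_H(\ba)^n$ of $n$-th powers is central. By a \emph{genuine cusp form} we mean a smooth genuine cuspidal function $\phi$ on $H(F)\bs\oH(\ba)$ that transforms by a unitary character under this preimage.

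Fix a nonzero rational differential $\omega_0$. For $u\in U$ and $\al\in\Delta$, let $u_\al$ be the $\al$-coordinate of $u$. We set
\[
W_\phi(g)=\int_{U(F)\bs U(\ba)}\phi(ug)\,\psi\Big(-\sum_{\al\in\Delta}\Res(u_\al\omega_0)\Big)\,du,
\]
where the measure has total mass one. For an index $\lam$ with $\lam_v\in Y$, let $\bfs_\lam$ be a lift of $\prod_v\lam_v(\varpi_v)$. The number $|W_\phi(\bfs_\lam)|$ does not depend on the lift.

Pull the $\mathbb K_2$-extension back to $G$, and push it out along the tame symbols $K_2(F_v)\to k_v^\times$ followed by the norms to $k^\times$. This gives a central extension $\tG(\ba)$ of $G(\ba)$ by $k^\times$. The Hilbert symbol is the $(q-1)/n$-th power of the composite symbol. Hence the pullback of $\oH(\ba)$ to $G(\ba)$ is a quotient of $\tG(\ba)$, and $\phi$ pulls back to a cuspidal function on $G(F)\bs\tG(\ba)$. Such a function has compact support \cite[I.2]{MW95}.

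\subsection{Bundles}\label{sec:bundles}

Let $N=\sum N_v\,v$ be a nonzero effective divisor with support $S$. We write
\[
R=\cO(\Sigma\setminus S),\qquad F_S=\prod_{v\in S}F_v,\qquad \fN=\prod_{v\in S}\varpi_v^{N_v}\cO_v.
\]
Let $K_N\subset G(F_S)$ be the principal congruence subgroup of level $N$, and put $K(N)=K_N\times\prod_{v\notin S}G(\cO_v)$.

Let $\cM$ be the stack of $G$-bundles on $\Sigma$ trivialized along $N$. It is smooth. An element $g\in G(F_S)$ defines a point $E(g)$ of $\cM$, by regluing the trivial bundle along $S$. An isomorphism $E(g)\to E(g')$ is an element $\gamma\in G(R)$ with $\gamma g\in g'K_N$. The same description holds in families. The tangent space at $E(g)$ is
\begin{equation}\label{eq:tangent}
H^1(\Sigma,\fg_{E(g)}(-N))=\fg(F_S)\big/\big(\fg(R)+\Ad(g)\fg(\fN)\big).
\end{equation}
By Serre duality, its dual is the space of \emph{Higgs fields} on $E(g)$. These are the $\varphi\in\fg\otimes\Omega(\Sigma\setminus S)$ such that $\Ad(g)^{-1}\varphi$ has a pole of order at most $N_v$ at each $v\in S$. The pairing is $\Res(\xi,\varphi)$.

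We use the standard geometric description of $\tG(\ba)$; see \cite[Sect.~12]{BD01}, \cite{Fal03}, \cite[Sect.~14]{VLaf18} and \cite{GL18}. The group $\tG(F_S)$ is the group of $k$-points of a central extension of the loop group by $\Gm$. This extension splits algebraically over the loop group of $U$, and we write $x\mapsto\tilde x$ for the splitting. There is a $\Gm$-torsor $\tM\to\cM$, pulled back from $\Bun_G$, such that $g\mapsto E(g)$ lifts to a morphism from the extended loop group to $\tM$. On isomorphism classes of $k$-points this gives
\[
\tM(k)=G(R)\bs\tG(F_S)/K_N=G(F)\bs\tG(\ba)/K(N).
\]
For the basic cover of $\SL_r$, the torsor $\tM$ is that of the determinant of cohomology or its inverse.

The torus $\bd=\Gm\times\Gm$ acts on $\tM$. The element $(s,c)$ changes the trivialization along $N$ by $\varrho(s)^{-1}$, and multiplies by $c$ in the fibers of $\tM\to\cM$.

\subsection{Sheaves}

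Fix a prime $\ell\ne p$ and an isomorphism $\Ql\simeq\mathbb C$. All functors are derived, and cohomology is taken over $\bar k$. For a function $h$, let $\cL_\psi(h)$ be the Artin-Schreier sheaf with trace function $\psi\circ h$.

\begin{Lem}\label{lem:clean}
Let $B$ be a variety, $\mathcal E$ a constructible complex on $B$, and $w\ge1$. Let $(y,z)$ be the coordinates on $\Aff^2$, and let $j$ be the inclusion of the open set $z\neq0$ in $B\times\Aff^2$. Then $j_*(\mathcal E\boxtimes\cL_\psi(y/z^w))$ vanishes along $z=0$.
\end{Lem}

\begin{proof}
The extension by zero of $\cL_\psi(y/z)$ to $\Aff^2$ is universally locally acyclic over the $z$-line \cite[Th\'eor\`eme 1.3.1.2]{Lau87}. By base change, the extension by zero $\overline{\cL}$ of $\cL_\psi(y/z^w)$ to $B\times\Aff^2$ is universally locally acyclic for the projection $\mathrm{pr}$ that forgets $y$. By \cite[Th.~finitude, Appendice, 2.10]{SGA}, the complex in the statement is therefore $\overline{\cL}\otimes \mathrm{pr}^*j_*(\mathcal E\boxtimes\Ql)$. The first factor vanishes along $z=0$.
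\end{proof}

We also use Braden's theorem, in the following special case.

\begin{Thm}[\cite{Bra03,Rz19}]\label{thm:braden}
Let $\Gm$ act on $V^+\times V^-\times B$, linearly with positive weights on $V^+$, linearly with negative weights on $V^-$, and trivially on the smooth variety $B$. Let $i^\pm$ be the inclusion of $V^\pm\times B$, and $\pi^\pm:V^\pm\times B\to B$ the projection. Let $\cK$ be a constructible complex whose pullback under the action is isomorphic to $\Ql\boxtimes\cK$. Then
\[
\pi^+_!(i^+)^*\cK\simeq\pi^-_*(i^-)^!\cK .
\]
\end{Thm}

\section{Whittaker coefficients as exponential sums}\label{sec:sums}

\subsection{Basic setup}\label{sec:setup}

Until the end of Sect.~\ref{sec:betti} we work on $G$. We fix $N$, a place $\infty\in S$, and a finitely supported function $\phi$ on $\tM(k)$. The following data vary:
\begin{itemize}
\item a dominant $a\in Y^{sc}$, and a lift $\tilde t$ of $t=a(\varpi_\infty)$;
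\item nonzero rational differentials $\omega_\al$, for $\al\in\Delta$.
\end{itemize}
Put $a_\infty=a$, and $a_v=0$ for $v\ne\infty$. Define $\lam_v\in Y^{ad}$ by
\begin{equation}\label{eq:lambda}
\la\al,\lam_v\ra=\ord_v\omega_\al+N_v+\la\al,a_v\ra\qquad(\al\in\Delta).
\end{equation}
We assume that every $\lam_v$ is dominant. The symbol $O(1)$ denotes a quantity bounded independently of the varying data. Summing \eqref{eq:lambda} over $v$ gives
\begin{equation}\label{eq:size}
\|\lam\|=\la2\rho,a\ra\deg\infty+O(1).
\end{equation}
Our goal is to estimate
\[
W(\phi;t,\omega)=\int_{U(F)\bs U(\ba)}\phi(\tilde u\tilde t)\,\psi\Big(\sum_{\al\in\Delta}\Res(u_\al\omega_\al)\Big)\,du.
\]

\subsection{An affine space of representatives}

Fix a lattice $\Lambda_0\subset F_S$ with $R+\Lambda_0=F_S$. For each root $\al$, choose a $k$-subspace $V_\al\subset\Lambda_0$ that is a complement of $R+\al(t)\fN$ in $F_S$. Thus
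\[
V_\al\simeq H^1(\Sigma,\cO(-\la\al,a\ra\infty-N)).
\]
For $\al>0$ we have $R\cap\al(t)\fN=0$, and $\dim V_\al=\la\al,a\ra\deg\infty+\deg N+g_\Sigma-1$. For $\al<0$ we have $\dim V_\al\le h^1(\cO(-N))$. Define affine spaces over $k$ by
\[
X=\prod_{\al>0}V_\al,\qquad X^-=\prod_{\al<0}V_\al .
\]
We embed them in the loop groups of $U$ and $U^-$ by $(x_\al)\mapsto\prod e_\al(x_\al)$, with the roots ordered by height. Their origins are denoted by $1$. By \eqref{eq:size},
\begin{equation}\label{eq:dimX}
\dim X=\|\lam\|+O(1),\qquad \dim X^-=O(1).
\end{equation}
Put $U_t=U(\ba)\cap tK(N)t^{-1}$.

\begin{Lem}\label{lem:reps}
Multiplication $U(F)\times X(k)\times U_t\to U(\ba)$ is bijective. The same holds after any finite extension of $k$.
\end{Lem}

\begin{proof}
For $\al>0$, the group $\ba$ is the direct sum of $F$, $V_\al$ and $\al(t)\fN\times\prod_{v\notin S}\cO_v$. This is the assertion for the graded pieces of the filtration of $U$ by height. That filtration is central, so the lemma follows by induction.
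\end{proof}

Let $f$ be the linear form on $X$ given by $f(x)=\sum_{\al\in\Delta}\Res(x_\al\omega_\al)$. Since $\lam$ is dominant, the integrand of $W(\phi;t,\omega)$ is right invariant under $U_t$. Lemma \ref{lem:reps} gives
\begin{equation}\label{eq:finite}
W(\phi;t,\omega)=q^{-\dim X}\sum_{x\in X(k)}\phi(\tilde x\tilde t)\,\psi(f(x)).
\end{equation}

\subsection{The cohomological formula}\label{sec:cohformula}

For $m_0\in\tM(k)$ and a character $\eta$ of $\bd(k)$, consider the function
\[
\phi_{m_0,\eta}(m)=\sum_{h\in\bd(k)}\eta(h)\,\#\Isom(h\cdot m_0,m)(k).
\]
The sum of these functions over $\eta$ is a positive multiple of the characteristic function of $m_0$. So $\phi$ is a finite linear combination of them, and \emph{we assume from now on that $\phi=\phi_{m_0,\eta}$}.

Let $\cL_\eta$ be the Kummer sheaf on $\bd$ with trace function $\eta$. Its order divides $q-1$. Let $o:\bd\to\tM$ be the orbit map of $m_0$, and put $\cG=o_!\cL_\eta$. We only use the pullbacks of $\cG$ to schemes, and we denote them by the same letter. Two properties follow from base change.
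\begin{enumerate}
\item[(G1)] The fibers of $o$ have dimension at most $2+\dim\Aut(m_0)$. Hence $\cG$ lies in degrees at most $O(1)$.
\item[(G2)] The pullback of $\cG$ under the action $\bd\times\tM\to\tM$ is $\cL_\eta\boxtimes\cG$.
\end{enumerate}

We map $X$ to $\tM$ by $x\mapsto\tilde x\tilde t$, and set
\[
Z=X\times_{\tM}\bd,\qquad \mathsf H^i=H^i_c\big(Z,\cL_\eta\otimes\cL_\psi(f)\big)=H^i_c\big(X,\cG\otimes\cL_\psi(f)\big).
\]
The sum in \eqref{eq:finite} is the sum of $\eta\cdot(\psi\circ f)$ over $Z(k)$. The Grothendieck-Lefschetz formula and Deligne's theorem \cite[3.3.1]{Del80} give
\begin{equation}\label{eq:deligne}
|W(\phi;t,\omega)|\le q^{-\dim X}\sum_i q^{i/2}\dim\mathsf H^i .
\end{equation}

\section{The critical locus}\label{sec:critical}

\subsection{A smooth thickening}

The map $X\to\tM$ need not be smooth. We repair this by adding a bounded number of variables.

Let $J$ be an affine open neighborhood of the identity in the smooth connected group that classifies $T$-bundles of degree zero trivialized along $N$. This group is a product of generalized Jacobians. Since $J$ is affine, the trivialization of the universal bundle along $N$ extends to the formal neighborhood of $S$. We choose the extension to be the standard one at $1\in J$.

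For $(x,y,u)\in X\times X^-\times J$, take the $G$-bundle induced from $u$ and reglue it along $S$ by $xyt$. This defines a morphism to $\cM$ that sends $(x,1,1)$ to $E(xt)$. Every line bundle on $X\times X^-\times J$ comes from $J$. After shrinking $J$, the morphism therefore lifts to $\tM$, and we choose the lift that sends $(1,1,1)$ to $\tilde t$. Units on $X$ are constant, so this lift restricts to $x\mapsto\tilde x\tilde t$ on $X$. Multiplying it by a further scalar in the fibers of $\tM\to\cM$, we obtain
\[
\mu:X^\sharp=X\times X^-\times J\times\Gm\longrightarrow\tM .
\]
We identify $X$ with $X\times\{(1,1,1)\}$, and extend $f$ to $X^\sharp$ through the first projection. Note that $\dim X^\sharp=\dim X+O(1)$.

Let $s\in\Gm$ act on $X^\sharp$ through conjugation by $\varrho(s)$ on $X$ and $X^-$, and trivially on $J\times\Gm$. The weights are positive on $X$ and negative on $X^-$. The function $f$ has weight $2$.

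\begin{Lem}\label{lem:chart}
\begin{enumerate}
\item There is an integer $b$ such that $\mu(s\cdot y)\simeq(s,s^b)\cdot\mu(y)$ as morphisms $\Gm\times X^\sharp\to\tM$.
\item The morphism $\mu$ is smooth at every point of $X$.
\end{enumerate}
\end{Lem}

\begin{proof}
Conjugating the gluing element by $\varrho(s)$ amounts to applying the automorphism $\varrho(s)$ of the $T$-bundle, and changing the trivialization along $N$ by $\varrho(s)^{-1}$. Hence $\mu(s\cdot y)$ and $(s,1)\cdot\mu(y)$ have the same image in $\cM$. They differ by a unit on $\Gm\times X^\sharp$ that equals $1$ at $s=1$. Such a unit is a power of $s$. This proves (1).

By \eqref{eq:tangent}, the tangent space of $\cM$ at $E(t)$ is the direct sum of the $V_\al$ and the tangent space of $J$. So $\mu$ is smooth at the origin of $X$. The smooth locus of $\mu$ is open, and it is stable under $\Gm$ by (1). The action contracts $X$ to its origin, which proves (2).
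\end{proof}

Let $\Xcr\subset X$ be the closed set of points of $X$ at which
\[
(f,\mu):X^\sharp\longrightarrow\Aff^1\times\tM
\]
is not smooth.

\subsection{Higgs fields}

Put $\varphi_0=\sum_{\al\in\Delta}\mathsf f_\al\,\omega_\al$. Since $\lam$ is dominant, $\varphi_0$ is a Higgs field on $E(t)$. Let $\cC$ be the scheme of pairs $(x,\varphi)$, where $x\in X$ and $\varphi$ is a Higgs field on $E(xt)$ with
\[
\varphi\in\varphi_0+\fb\otimes\Omega(\Sigma\setminus S).
\]
For fixed $t$ and $\omega$, the poles of $\varphi$ are bounded independently of $x$. So $\cC$ is a closed subscheme of a finite-dimensional affine space.

\begin{Lem}\label{lem:higgs}
The set $\Xcr$ is contained in the image of $\cC\to X$.
\end{Lem}

\begin{proof}
We work over $\bar k$. Let $x\in\Xcr$. Since $\mu$ is smooth at $x$, the form $df$ is the pullback of a cotangent vector of $\tM$. As $f$ does not involve the factor $\Gm$ of $X^\sharp$, this cotangent vector comes from $\cM$. So it is a Higgs field $\varphi$ on $E(xt)$.

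A tangent vector $\dot x$ of $X$ maps to the class of $\dot xx^{-1}\in\fu(F_S)$ in \eqref{eq:tangent}. Moreover $df(\dot x)=\Res(\dot xx^{-1},\varphi_0)$. Consequently the linear form
\[
\xi\longmapsto\Res(\xi,\varphi-\varphi_0)
\]
on $\fu(F_S)$ vanishes on all the $\dot xx^{-1}$. It also vanishes on $\fu(R)+\Ad(xt)\fu(\fN)$. Indeed, $\varphi$ kills this subspace because it is a Higgs field. So does $\varphi_0$, which only sees the simple root coordinates, and these are unchanged by $\Ad(x)$.

The vectors $\dot xx^{-1}$ and this subspace together span $\fu(F_S)$. To see this, pass to the graded pieces for the height, where it becomes $V_\al+R+\al(t)\fN=F_S$. Hence the linear form is zero, and $\varphi-\varphi_0$ takes values in $\fu^\perp=\fb$.
\end{proof}

\subsection{The dimension}

\begin{Ex}
Let $G=\SL_2$, and let $D=\sum_v\la\al,\lam_v\ra\,v$. Up to normalization, the Higgs field at a point of $\cC$ is
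\[
\varphi=\begin{pmatrix}b&c\\ \omega&-b\end{pmatrix}.
\]
The quadratic differential $\theta=b^2+c\omega$ lies in the fixed space $H^0(\Omega(N)^{\otimes2})$. Away from $S$, the entry $b$ is a square root of $\theta$ modulo $D$. Up to a bounded number of parameters, $\theta$ and this square root determine the point of $\cC$. If $D$ is squarefree, there are finitely many square roots, however large $D$ is. If $D=D'+2D''$ with $D'$ squarefree, then the square roots of $\theta=0$ depend on $\deg D''$ parameters.
\end{Ex}

\begin{Prop}\label{prop:dimension}
We have
\[
\dim\Xcr\le\tfrac12\big(\|\lam\|-\|\lam^\circ\|\big)+O(1).
\]
\end{Prop}

\begin{proof}
By Lemma \ref{lem:higgs}, it is enough to bound $\dim\cC$. The invariant polynomials $I_j$ define a morphism
\[
\cC\longrightarrow\mathcal A=\bigoplus_jH^0\big(\Sigma,\Omega(N)^{\otimes d_j}\big),
\]
and $\dim\mathcal A=O(1)$. Let $\cC_0$ be the fiber over $0$. The group $\Gm$ acts on $\cC$ by
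\[
s\cdot(x,\varphi)=\big(\varrho(s)x\varrho(s)^{-1},\ s^2\Ad(\varrho(s))\varphi\big).
\]
The operator $s^2\Ad(\varrho(s))$ fixes $\varphi_0$ and has positive weights on $\fb$. So the action contracts $\cC$ to the point $(1,\varphi_0)\in\cC_0$. Every irreducible component of $\cC$ is closed and stable under $\Gm$, and therefore meets $\cC_0$. By Krull's theorem,
\[
\dim\cC\le\dim\cC_0+\dim\mathcal A .
\]

We bound $\dim\cC_0$ by counting points. Let $k'$ be a finite extension of $k$ over which all places in $S$ and in the support of $\lam$ split completely. Let $F'$ and $\ba'$ be the function field and the adeles of $\Sigma_{k'}$. We extend $N$, $a_v$ and $\lam$ to the places of $F'$ by pullback.

Let $(x,\varphi)\in\cC_0(k')$. The element $\varphi_0/\omega_0$ is conjugate to $\mathsf f$ under the $F'$-points of the adjoint torus. So Lemma \ref{lem:kostant} gives a unique $\gamma\in U(F')$ with $\varphi=\Ad(\gamma)\varphi_0$. Put $u=\gamma^{-1}x\in U(\ba')$. By Lemma \ref{lem:reps}, the coset $uU_t$ determines $\gamma$ and $x$, and hence the point $(x,\varphi)$.

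Let $v$ be a place of $F'$, and put $g_v=u_v\varpi_v^{a_v}$. Then $\Ad(g_v)^{-1}\varphi_0$ has a pole of order at most $N_v$. Write
\[
g_v\in U^-(F'_v)\,\varpi_v^{a_v-\beta_v}\,G(\cO'_v),\qquad\beta_v\in Y^{sc}.
\]
Conjugation by $U^-$ does not change the components of $\varphi_0$ along the negative simple roots. The condition on the pole therefore implies
\[
\ord_v\omega_\al+\la\al,a_v-\beta_v\ra+N_v\geq0\qquad(\al\in\Delta).
\]
By \eqref{eq:lambda}, this says that $\lam_v-\beta_v$ is dominant. Hence $\lam_v-\beta_v\geq\lam_v^\circ$, and
\[
\la\rho,\beta_v\ra\le\la\rho,\lam_v-\lam_v^\circ\ra .
\]
By Lemma \ref{lem:gk}, $\beta_v$ is a sum of positive coroots, so it has finitely many possible values. For each of them, the coset $g_vG(\cO'_v)$ has at most $\mathcal P(\beta_v)|k'_v|^{\la\rho,\beta_v\ra}$ possible values. If $\lam_v=0$, then $\beta_v=0$ and there is just one.

The cosets $g_vG(\cO'_v)$, for all $v$, determine $uU_t$ up to $|k'|^{\dim U\deg N}$ choices. Altogether,
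\[
\#\cC_0(k')\le M\,|k'|^{\,\sum_v\la\rho,\lam_v-\lam_v^\circ\ra\deg v\,+\,\dim U\deg N},
\]
where the sum is over the places of $F$ and $M$ does not depend on $k'$. By the Lang-Weil estimate, $\dim\cC_0$ is at most the exponent on the right. That exponent is $\frac12(\|\lam\|-\|\lam^\circ\|)+O(1)$.
\end{proof}

\section{A vanishing theorem}\label{sec:vanishing}

The trivial bound for the top nonzero degree of $\mathsf H^\bullet$ is $2\dim X+O(1)$. We now replace one of the two copies of $\dim X$ by the dimension of the critical locus.

\begin{Thm}\label{thm:vanishing}
We have $\mathsf H^i=0$ for $i>\dim X+\dim\Xcr+O(1)$. If $\Xcr$ is empty, then all $\mathsf H^i$ vanish.
\end{Thm}

\begin{proof}
Compose the action of $\Gm$ on $X^\sharp$ with $s\mapsto s^{q-1}$. For the new action, $f$ has weight $w=2(q-1)$. By (G2) and Lemma \ref{lem:chart}(1), the pullback of $\cG$ under the new action is $\Ql\boxtimes\cG$, because the order of $\cL_\eta$ divides $q-1$.

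Let $\Gm$ act with weight one on a further coordinate $z\in\Aff^1$. Let $j:X^\sharp\times\Gm\to X^\sharp\times\Aff^1$ be the inclusion, and put
\[
\cF=\cG\otimes\cL_\psi(f/z^w),\qquad \cK=j_*\cF,\qquad \cQ=\cK|_{X\times\{0\}} .
\]
The function $f/z^w$ is invariant. By smooth base change, $\cK$ satisfies the hypothesis of Theorem \ref{thm:braden}.

\textit{Step 1: $\mathsf H^i$ is a direct summand of $H^{i+1}_c(X,\cQ)$.} We apply Theorem \ref{thm:braden} with $V^+=X\times\Aff^1$, $V^-=X^-$ and $B=J\times\Gm$. The subvariety $V^-\times B$ lies in $z=0$, so $(i^-)^!j_*=0$. Hence $\pi^+_!(i^+)^*\cK=0$. Taking the stalk at $(1,1)\in B$ gives
\[
R\Gamma_c(X\times\Aff^1,\cK)=0.
\]
The long exact sequence for $X\times\Gm\subset X\times\Aff^1$ now yields
\[
H^{i+1}_c(X,\cQ)\simeq H^{i+2}_c(X\times\Gm,\cF).
\]
The automorphism $(x,z)\mapsto(z\cdot x,z)$ of $X\times\Gm$ pulls $\cF$ back to $(\cG\otimes\cL_\psi(f))\boxtimes\Ql$. By the K\"unneth formula, the right-hand side contains $\mathsf H^i\otimes H^2_c(\Gm,\Ql)$ as a direct summand.

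\textit{Step 2: $\cQ$ is supported on $\Xcr$.} Let $x\in X\setminus\Xcr$, and let $O$ be an open neighborhood of $x$ in $X^\sharp$ on which $(f,\mu)$ is smooth. Choose a smooth morphism from a variety $B'$ to $\tM$ whose image contains $\mu(x)$. Then $O\times_{\tM}B'$ is smooth both over $O$ and over $\Aff^1\times B'$. On its product with $\Gm$, the pullback of $\cF$ agrees with the pullback of $\cG|_{B'}\boxtimes\cL_\psi(y/z^w)$. The functor $j_*$ commutes with smooth base change. So $\cQ_x=0$ by Lemma \ref{lem:clean}.

\textit{Step 3: degrees.} We use the middle perversity. By (G1), the complex $\cF$ lies in ${}^pD^{\le d}$ for some
\[
d=\dim X^\sharp+O(1)=\dim X+O(1).
\]
The morphism $j$ is affine, so $j_*$ is right $t$-exact \cite[4.1.1]{BBD82}. Restriction to a closed subvariety is also right $t$-exact. Hence $\cQ\in{}^pD^{\le d}$. Together with Step 2, this shows that the support of the cohomology sheaf $\mathcal H^m(\cQ)$ has dimension at most $\min(d-m,\dim\Xcr)$. Thus $H^{m'}_c(X,\mathcal H^m(\cQ))$ can be nonzero only when
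\[
m+m'\le m+2\min(d-m,\dim\Xcr)\le d+\dim\Xcr .
\]
So $H^i_c(X,\cQ)=0$ for $i>d+\dim\Xcr$, and Step 1 completes the proof.
\end{proof}

\section{Betti numbers}\label{sec:betti}

The variety $Z$ will be defined by equations of bounded degree. The sheaf $\cL_\eta$, however, is attached to a unit on $Z$ whose degree grows with $\lam$. We therefore need an estimate that does not depend on this unit.

\subsection{Tame twists}

\begin{Lem}\label{lem:betti}
For each $\delta\geq1$ there is a constant $c(\delta)$, independent of $p$, with the following property. Let $V$ be a smooth equidimensional closed subscheme of an affine space over $\bar k$ of dimension at most $m$, where $m\ge1$. Suppose that $V$ is defined by at most $m$ equations of degree at most $\delta$. Let $h$ be a polynomial of degree at most $\delta$, and let $\cL$ be a rank one local system on $V$ of finite order prime to $p$. Then
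\[
\sum_i\dim H^i_c\big(V,\cL\otimes\cL_\psi(h)\big)\le c(\delta)^m .
\]
\end{Lem}

\begin{proof}
For trivial $\cL$, a bound $c_0(\delta)^m$ is given by \cite[Theorem 12]{Kat01}.

We claim that the Euler characteristic does not depend on $\cL$. Let $V'\to V$ be the torsor under $\Gamma_1\times\Gamma_2$ from which $\cL$ and $\cL_\psi(h)$ arise, where $\Gamma_1$ is cyclic of order prime to $p$ and $\Gamma_2=k$. A nontrivial element $\sigma\in\Gamma_1$ has no fixed point on $V'$. By \cite[Theorem 3.2]{DL76}, every element $(\sigma,\upsilon)$ then has trace zero on the virtual representation $\sum(-1)^iH_c^i(V',\Ql)$. So the multiplicity of a character of $\Gamma_1\times\Gamma_2$ in this virtual representation depends only on its restriction to $\Gamma_2$. This proves the claim. In particular, the Euler characteristic has absolute value at most $c_0(\delta)^m$.

Let $\mathcal E$ be the dual of $\cL\otimes\cL_\psi(h)$. By Poincar\'e duality, we must bound $\beta(V)=\sum_i\dim H^i(V,\mathcal E)$. If $\dim V=0$, this is the Euler characteristic. Otherwise, let $V_1$ be the intersection of $V$ with a general affine hyperplane. It is empty, or smooth of pure dimension $\dim V-1$, and it satisfies the hypotheses of the lemma with the same $m$ and $\delta$. Since $V$ is affine, $H^i(V,\mathcal E)=0$ for $i>\dim V$. By Deligne's weak Lefschetz theorem for a general hyperplane \cite[Corollary 3.4.1]{Kat93}, the restriction
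\[
H^i(V,\mathcal E)\longrightarrow H^i(V_1,\mathcal E)
\]
is injective for $i<\dim V$. The remaining Betti number is determined by these and the Euler characteristic. Hence
\[
\beta(V)\le c_0(\delta)^m+2\beta(V_1).
\]
By induction on the dimension, $\beta(V)\le2^{m+1}c_0(\delta)^m$.
\end{proof}

\subsection{Equations}

\begin{Prop}\label{prop:betti}
There is a constant $C$, depending only on the root system of $G$, such that
\[
\sum_i\dim\mathsf H^i\le C^{\|\lam\|+O(1)} .
\]
\end{Prop}

\begin{proof}
The scheme $Z$ may be singular, so we first embed it in a smooth one. Let $E(g_0)$ be the image of $m_0$ in $\cM$. As $G$ is simply connected, $\fg$ is spanned by the conjugates of the root spaces under $G(k)$. By \eqref{eq:tangent}, we can choose roots $\beta_i$ and elements $h_i\in G(k)$, $\xi_i\in F_S$, for $1\le i\le b$, such that the family
\[
g(u)=\Big(\prod_{i=1}^bh_i\,e_{\beta_i}(u_i\xi_i)\,h_i^{-1}\Big)g_0,\qquad u\in\Aff^b,
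\]
defines a morphism $u\mapsto E(g(u))$ that is smooth on an affine open neighborhood $B$ of $0$. Lift this morphism to $\tM$, with $0$ mapping to $m_0$. These choices do not depend on the varying data.

The action of $\bd$ gives a smooth morphism $B\times\bd\to\tM$. Put
\[
Z'=X\times_{\tM}(B\times\bd).
\]
Then $Z'$ is smooth over $X$ of constant relative dimension, so it is smooth and equidimensional. It carries the sheaf $\cL_\eta$, and $Z$ is the subscheme $u=0$. Let $y_1,\dots,y_b$ be new variables. Integrating them out gives
\begin{equation}\label{eq:thick}
\mathsf H^i\simeq H^{i+2b}_c\Big(Z'\times\Aff^b,\ \cL_\eta\otimes\cL_\psi\big(f+\textstyle\sum_iy_iu_i\big)\Big).
\end{equation}

We now write down equations for $Z'$. The second coordinate of $\bd$ is determined by the other data, because $\tM\to\cM$ is a $\Gm$-torsor. So $Z'$ is the scheme of quadruples $(x,u,s,\gamma)$ with $x\in X$, $(u,s)\in B\times\Gm$, $\gamma\in G(R)$ and
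\begin{equation}\label{eq:congruence}
\varrho(s)\,g(u)^{-1}\,\gamma\,x\,t\in K_N .
\end{equation}
Fix a closed embedding of the Chevalley group $G$ in a matrix space over $\mathbb Z$, given by a faithful representation of determinant one. In what follows, $c_1,c_2,\dots$ depend only on this embedding.
\begin{itemize}
\item The matrix $\varrho(s)g(u)^{-1}$ is a linear combination of finitely many fixed matrices over $F_S$, whose coefficients are monomials in $u$ and $s^{\pm1}$. Embed $B\times\Gm$ in an affine space whose coordinates include the $u_i$ and these monomials. After adding more coordinates, we may assume that it is cut out by quadrics. This uses $O(1)$ variables and equations.
\item The entries of $x$ and $x^{-1}$ are polynomials of degree at most $c_1$ in the coordinates of $X$. Their poles have order $O(1)$, since $V_\al\subset\Lambda_0$.
\item By \eqref{eq:size}, the entries of $t^{\pm1}$ have polar divisors of degree at most $c_2\|\lam\|+O(1)$.
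\item By \eqref{eq:congruence} and the previous items, the entries of $\gamma$ lie in $H^0(\Sigma,\cO(P))$, for an effective divisor $P$ supported on $S$ of degree at most $c_2\|\lam\|+O(1)$. We take their coordinates in a basis of this space as variables.
\end{itemize}
Each defining equation of $G$, applied to $\gamma$, takes values in $H^0(\Sigma,\cO(c_3P))$. So the condition $\gamma\in G(R)$ consists of at most $c_4\|\lam\|+O(1)$ equations of degree at most $c_3$. The matrix in \eqref{eq:congruence} has polar divisor of degree at most $2c_2\|\lam\|+O(1)$. To say that it is congruent to $1$ modulo $\fN$ is to prescribe at most $c_5\|\lam\|+O(1)$ Laurent coefficients. Each of these is a polynomial of degree at most $c_1+2$ in our variables.

In view of \eqref{eq:dimX}, the smooth scheme $Z'\times\Aff^b$ is thus defined by at most $c_6\|\lam\|+O(1)$ equations of degree at most $c_7$, in at most $c_6\|\lam\|+O(1)$ variables. The phase in \eqref{eq:thick} has degree at most two, and $\cL_\eta$ has order prime to $p$. Lemma \ref{lem:betti} now gives the result.
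\end{proof}

\section{Main result}\label{sec:main}

\subsection{Statement}

\begin{Thm}\label{thm:main}
For each root system there is a constant $C$ with the following property. Let $H$ be a split connected reductive group with this root system over a global function field $F$ of very good characteristic. Let $\oH(\ba)$ be a Brylinski-Deligne cover of $H(\ba)$, and let $\phi$ be a genuine cusp form on it. Then there is a constant $A$ such that
\[
|W_\phi(\bfs_\lam)|\le A\,C^{\|\lam\|}\,q^{-(\|\lam\|+\|\lam^\circ\|)/4}
\]
for every index $\lam$.
\end{Thm}

\begin{Rem}
\begin{enumerate}
\item Cuspidality is used only to ensure compact support. The form $\phi$ need not be a Hecke eigenform, and its ramification is arbitrary.
\item For every index, the bound is at most $A\,C^{\|\lam\|}\delta_B^{1/4}(\bfs_\lam)$. So for large $q$ it is a power saving on every group, including those without minuscule coweights.
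\item The constant $C$ is effectively computable but large.
\end{enumerate}
\end{Rem}

\subsection{Proof of Theorem \ref{thm:main}: the simply connected setting}

We first consider the situation of Sect.~\ref{sec:setup}. By linearity, we may take $\phi=\phi_{m_0,\eta}$ as in Sect.~\ref{sec:cohformula}. By Theorem \ref{thm:vanishing}, Proposition \ref{prop:dimension} and \eqref{eq:dimX}, the group $\mathsf H^i$ vanishes for
\[
i>\|\lam\|+\tfrac12\big(\|\lam\|-\|\lam^\circ\|\big)+O(1).
\]
Insert this and Proposition \ref{prop:betti} into \eqref{eq:deligne}. The exponent of $q$ is
\[
-\|\lam\|+\tfrac12\|\lam\|+\tfrac14\big(\|\lam\|-\|\lam^\circ\|\big)+O(1).
\]
Hence, for every finitely supported function $\phi$ on $\tM(k)$,
\begin{equation}\label{eq:sc}
|W(\phi;t,\omega)|\ll_{\phi,N}C^{\|\lam\|}\,q^{-(\|\lam\|+\|\lam^\circ\|)/4},
\end{equation}
where $\lam$ is defined by \eqref{eq:lambda}.

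\subsection{Proof of Theorem \ref{thm:main}: the general case}

Let $\phi$ be a genuine cusp form on $\oH(\ba)$. Choose a compact open subgroup $K_T\subset T_H(\ba)$ whose elements have lifts that fix $\phi$, and fix a place $\infty$. The group $\ba^\times/F^\times\varpi_\infty^{\mathbb Z}$ is compact. The lattice generated by $Y^{sc}$ and by $n$ times the cocharacters of $Z_H$ has finite index in $Y$. So there is a finite set $\Xi\subset T_H(\ba)$ such that, for every index $\lam$,
\begin{equation}\label{eq:decomp}
\prod_v\lam_v(\varpi_v)=\gamma\cdot a(\varpi_\infty)\cdot\xi\cdot z\cdot\kappa
\end{equation}
with $\gamma\in T_H(F)$, $a\in Y^{sc}$, $\xi\in\Xi$, $z\in Z_H(\ba)^n$ and $\kappa\in K_T$.

Apply a simple root $\al$ to \eqref{eq:decomp} and take degrees. Since $\lam$ is dominant, $\la\al,a\ra$ is bounded below independently of $\lam$. After adding a fixed multiple of $\varrho$ to $a$ and changing $\Xi$ accordingly, we may assume that $a$ is dominant.

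For $\xi\in\Xi$, choose a lift $\bar\xi$, and let $\phi_\xi$ be the pullback of $g\mapsto\phi(g\bar\xi)$ to $\tG(\ba)$. By Sect.~\ref{sec:covers}, it has compact support modulo $G(F)$. Choose $N$, with $\infty$ in its support, so large that the following conditions hold for all $\xi\in\Xi$:
\begin{itemize}
\item $\phi_\xi$ is right invariant under $K(N)$;
\item $N_v+\ord_v\omega_0-\ord_v\al(\xi)$ is nonnegative for all $v$ and all $\al\in\Delta$, and it vanishes for $v\notin S$.
\end{itemize}
Then $\phi_\xi$ is a finitely supported function on $\tM(k)$.

Put $t=a(\varpi_\infty)$ and $\omega_\al=-\al(\gamma)\omega_0$. We use the left invariance of $\phi$ under $\gamma$ and substitute $u\mapsto\gamma u\gamma^{-1}$ in the integral. Lifts of $z$ and $\kappa$ act on $\phi$ by scalars of modulus one. We obtain
\[
|W_\phi(\bfs_\lam)|=|W(\phi_\xi;t,\omega)|.
\]
Let $\lam'$ be the family attached to $t$ and $\omega$ by \eqref{eq:lambda}. By \eqref{eq:decomp},
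\[
\la\al,\lam'_v\ra=\la\al,\lam_v\ra+N_v+\ord_v\omega_0-\ord_v\al(\xi)\qquad(\al\in\Delta).
\]
Thus $\lam'$ is dominant. It agrees with the image of $\lam$ in $Y^{ad}$ outside $S$, and differs from it by a bounded amount on $S$. Since there are only finitely many minuscule coweights in $Y^{ad}$, we get
\[
\|\lam'\|=\|\lam\|+O(1),\qquad\|(\lam')^\circ\|=\|\lam^\circ\|+O(1).
\]
The theorem follows by applying \eqref{eq:sc} to the finitely many functions $\phi_\xi$. \qed

\subsection{The case of general linear groups}

Let $H=\GL_r$. For an index $\lam$, put $D=\sum_v(\lam_{v,1}-\lam_{v,r})\,v$.

\begin{Cor}\label{cor:gl}
For each $r\ge2$ there is a constant $C_r$ with the following property. Assume that $p\nmid r$, and let $\phi$ be a genuine cusp form on a Brylinski-Deligne cover of $\GL_r(\ba)$.
\begin{enumerate}
\item If $D$ is squarefree, then
\[
\delta_B^{-1/2}(\bfs_\lam)\,|W_\phi(\bfs_\lam)|\ll_\phi C_r^{\deg D}.
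\]
In particular, the left side is $O_\phi(|D|^\epsilon)$ as soon as $q\ge C_r^{1/\epsilon}$.
\item If $r=2$ and $D=D'+2D''$ with $D'$ squarefree, then
\[
\delta_B^{-1/2}(\bfs_\lam)\,|W_\phi(\bfs_\lam)|\ll_\phi C_2^{\deg D}\,|D''|^{1/2}.
\]
\end{enumerate}
\end{Cor}

\begin{proof}
We have
\[
\la2\rho,\lam_v\ra=\sum_{i=1}^{r-1}i(r-i)(\lam_{v,i}-\lam_{v,i+1}),
\]
so that $\|\lam\|\le\frac{r^2}4\deg D$. If $D$ is squarefree, then $\lam=\lam^\circ$, and (1) follows from Theorem \ref{thm:main}. For $r=2$ we have $\|\lam\|=\deg D$ and $\|\lam^\circ\|=\deg D'$, which gives (2).
\end{proof}

\begin{Rem}
Some condition on the index is necessary for the Ramanujan bound. On the double cover of $\GL_2$, the cuspidal theta series of one-dimensional quadratic spaces have normalized coefficients of size $|D''|^{1/2}$ along a fixed square class. So the exponent of $|D''|$ in (2) cannot be lowered for all covers and all cusp forms.
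\end{Rem}

\end{document}
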